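\documentclass[twocolumn,aps,prl,reprint]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\Im}{{\rm Im\,}}
\renewcommand{\Re}{{\rm Re\,}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\pt}{\mathbf{a}}
\newcommand{\qed}{\hfill$\square$}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Analyticity of the delocalized phase of the Anderson model on regular trees.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is no second transition in the local Green function of the Anderson model inside the delocalized phase of the Bethe lattice. For every branching number $K\ge 2$ and every distribution of on-site energies with a finite moment of some positive order, a non-real solution of the Abou-Chacra--Anderson--Thouless equation is unique and depends analytically on that distribution. The disorder need not be weak. For Gaussian disorder all moments of the local density of states, its typical value and the Lyapunov exponent are therefore real-analytic in energy and disorder strength up to the mobility edge. For the box distribution they are infinitely differentiable, as is the Green function of almost every sample. The same regularity holds for the thermodynamic limit of energy-smoothed participation ratios on random regular graphs. It also holds for the fractal dimension of the outgoing current on the tree, which lies strictly between $0$ and $1$. In these observables a first order ergodic transition is excluded, and for analytic families of distributions so is a transition of infinite order.
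\end{abstract}

\maketitle

{\it Introduction.}--The theory of many-body localization \cite{BAA} raised the question of whether an isolated quantum system can have more than one kind of extended phase. The standard testing ground is the one-particle Anderson model on a tree, which imitates the branching structure of Fock space \cite{AGKL}. On the Bethe lattice (BL) the Green function obeys a closed stochastic recursion, found by Abou-Chacra, Anderson and Thouless (ACAT) \cite{ACAT}. A random regular graph (RRG) is the finite version of the BL without a boundary.

Altshuler, Cuevas, Ioffe and Kravtsov \cite{ACIK} combined population dynamics for this recursion with diagonalization of RRG with $K=2$. They concluded that the delocalized phase splits into an ergodic and a non-ergodic part, with a first order transition at disorder $W_E\approx 10$, well below the localization threshold $W_c\approx 18$. They related $W_E$ to a special value of the Lyapunov exponent of the BL, and the picture was developed in Ref.~\cite{KAI}. Other analytical and numerical studies found a crossover instead \cite{TMS,BT,TM}. Neither side of this debate rests on proofs.

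Rigorous work has concentrated on the existence of extended states. They are known to exist at weak disorder \cite{Klein,ASW,FHS,DS,JL}, under the criterion of Aizenman and Warzel \cite{AW}, and up to a mobility edge at large $K$ \cite{AL}. On RRG, quantum ergodicity \cite{AS} and, in a recent preprint, Wigner--Dyson statistics \cite{OAI} have been obtained at weak disorder. Liu and Lopatto \cite{LL} bounded a window-averaged participation ratio for Gaussian disorder and large $K$. Analyticity has been shown in special regimes for the {\it mean} density of states \cite{AK,Kam}, but this quantity does not distinguish extended from localized states. To our knowledge, no published result excludes a second transition at intermediate disorder.

In this paper we exclude it for the statistics of the local Green function, at every $K\ge2$ and in the entire delocalized phase. The main result is analyticity in the distribution of the disorder (Theorem~\ref{th:an}). Smoothness alone would leave a gap, because the localization transition on the BL is itself predicted to be an essential singularity \cite{MF}. The box distribution of Ref.~\cite{ACIK} does not depend analytically on its width, so we treat that dependence separately (Theorem~\ref{th:box}). Proofs not given in the main text are in the Supplementary material.

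{\it The model and the delocalized phase.}--We consider
\be
H=\sum_x\varepsilon_x|x\rangle\langle x|+\sum_{x\sim y}|x\rangle\langle y|
\ee
on the tree of degree $K+1\ge3$, with independent identically distributed $\varepsilon_x$. Put $v_x=\varepsilon_x-E$ and let $\nu$ be the law of $v_x$. Thus $\nu$ encodes both the energy and the disorder. Let $G$ be a diagonal element of $(H-E-i\eta)^{-1}$, and let $\Gamma$ be the corresponding element at the root of a forward subtree. Then
\be\label{ACAT}
\Gamma=\frac{1}{v-i\eta-\sum_{j=1}^{K}\Gamma_j},\quad
G=\frac{1}{v-i\eta-\sum_{j=0}^{K}\Gamma_j},
\ee
where $v$ and the $\Gamma_j$ are independent and each $\Gamma_j$ has the law of $\Gamma$. The local density of states (LDoS) is $\rho=\Im G/\pi$, its typical value is $\rho_{\rm typ}=\exp\E\ln\rho$, and the Lyapunov exponent is $L=-\E\ln|\Gamma|$.

Let $\Hh$ be the open upper half-plane. For $\eta>0$ the first equation in (\ref{ACAT}) has exactly one solution $\mu_{\nu,\eta}$ among probability laws on $\Hh$. This is standard: the influence of distant generations on the root decays by the Combes--Thomas estimate \cite{AWbook}. We call $\nu$ {\it delocalized} if the equation has a solution on $\Hh$ at $\eta=0$.

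This is the usual notion. If $\nu$ has no atoms, as for box or Gaussian disorder, and is not delocalized, then $\Im\Gamma\to0$ in probability as $\eta\to0$. For any disorder covered by Theorem~\ref{th:an}, the delocalized energies coincide up to a null set with the essential support of the absolutely continuous spectrum. Both facts are checked in the Supplementary material.

{\it Analyticity in the law of the disorder.}--Fix $s>0$. For a complex measure on the real line set
\be
\|\nu\|_s=\int(1+v^2)^s\,d|\nu|(v).
\ee
Let ${\cal P}_s$ be the set of probability laws with $\|\nu\|_s<\infty$. Convergence in ${\cal P}_s$ means weak convergence together with convergence of $\|\nu\|_s$.

To specify the observables we treat $\Gamma$ and $\bar\Gamma$ as independent variables. Let $\Omega$ be the set of pairs $\pt=(\alpha,\alpha^*)$ with $\Im\alpha>0>\Im\alpha^*$, and put
\be
Z(\gamma)=\frac{1+|\gamma|^2}{\Im\gamma},\quad
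w(\pt)=\max\{Z(\alpha),Z(\overline{\alpha^*})\}^s .
\ee
A measurable function $f(v;\Gamma_1,\dots,\Gamma_n)$ is {\it admissible} if it is the value at $\pt_j=(\Gamma_j,\bar\Gamma_j)$ of a function that is holomorphic on $\Omega^n$ and bounded by $C(1+v^2)^s\prod_jw(\pt_j)$. Examples are $\ln\rho$, $\ln|\Gamma|$ and $\rho^q$ with real $|q|\le s$.

\begin{theorem}\label{th:an}
Let $K\ge2$, $s>0$, and let $\nu_0\in{\cal P}_s$ be delocalized.

(a) The solution $\mu_{\nu_0,0}$ on $\Hh$ is unique, and $\E Z(\Gamma)^s<\infty$. All laws in a neighborhood of $\nu_0$ in ${\cal P}_s$ are delocalized. If $\nu\to\nu_0$ in ${\cal P}_s$ and $\eta\to0$ with $\eta\ge0$, then $\mu_{\nu,\eta}\to\mu_{\nu_0,0}$ weakly and $Z(\Gamma)^s$ is uniformly integrable.

(b) There is $r>0$ such that, for every admissible $f$, the average
\[
\nu\mapsto\int f\,d\nu\,d\mu_{\nu,0}^{\otimes n}
\]
extends to a bounded holomorphic function on the ball $\|\nu-\nu_0\|_s<r$ of complex measures of total mass one.
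\end{theorem}

Consequently, along any family of laws that is analytic in the norm $\|\cdot\|_s$, admissible averages are real-analytic wherever the law is delocalized. The following families qualify, because their densities or weights continue to complex parameters with an integrable majorant.

(i) Gaussian disorder of width $W$, for every $s$. Hence $\rho_{\rm typ}$, $L$ and all moments $\E\rho^q$ are real-analytic in $(E,W)$ throughout the delocalized phase.

(ii) Cauchy disorder, for $s<1/2$. This covers $\rho_{\rm typ}$.

(iii) The box distribution convolved with a Gaussian of any fixed width $\sigma>0$, for every $s$.

(iv) A binary alloy at fixed energy, as a function of the concentration. In particular, the expansion in the concentration of impurities of any strength converges at $|E|<2\sqrt K$, where the clean lattice is delocalized.

{\it Linear stability of the ACAT recursion.}--Klein \cite{Klein} applied the implicit function theorem at zero disorder, where the solution is explicit. At finite disorder it is not explicit, and the task is to show that it is nevertheless non-degenerate.

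Let $B$ be the Banach space of holomorphic functions on $\Omega$ with norm $\sup|f|/w$. Fix a solution $\mu$ on $\Hh$ at $\eta=0$. Put $\xi=\Gamma_2+\dots+\Gamma_K-v$, which lies in $\Hh$ because $K\ge2$, and define
\be\label{P}
\Phi_\xi(\pt)=\Big(\frac{-1}{\alpha+\xi},\frac{-1}{\alpha^*+\bar\xi}\Big),\quad
Pf=\E\,f\circ\Phi_\xi .
\ee
The linearized recursion is the adjoint of $KP$. We show in the Supplementary material that $\E Z(\Gamma)^s<\infty$ and that $P^2$ is compact on $B$. The use of holomorphic functions to gain compactness goes back to Ruelle \cite{Ruelle}. Analyticity in the law of the randomness has a precedent in the linear problem of random matrix products \cite{Peres,ADM}.

What remains is to locate the eigenvalues. This is done by current conservation: the branching ratios $t_j=\Im\Gamma_j/\sum_{l=1}^K\Im\Gamma_l$ are positive and sum to one.

\begin{lemma}\label{lem:stab}
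Suppose that $f\in B$ is not constant and $KPf=\lambda f+{\rm const}$ with $|\lambda|\ge1$. Then $|\lambda|=1$ and $\lambda\ne1$.
\end{lemma}

{\it Proof.} Let $k\ge1$ be the lowest order of a derivative $\partial_\alpha^a\partial_{\alpha^*}^bf$, $a+b=k$, that does not vanish at all points $(\gamma,\bar\gamma)$ with $\gamma\in{\rm supp}\,\mu$. It exists because $f$ is holomorphic and not constant. For this derivative set
\[
g(\gamma)=(\Im\gamma)^k\,\partial_\alpha^a\partial_{\alpha^*}^bf(\gamma,\bar\gamma).
\]
Cauchy's estimate on discs of radius $\Im\gamma/2$ gives $|g|\le CZ^s$. Hence $0<\E|g(\Gamma)|<\infty$.

Differentiate the eigenvalue equation at $\Gamma_1\in{\rm supp}\,\mu$. The image $\Gamma=-1/(\Gamma_1+\xi)$ lies in ${\rm supp}\,\mu$ almost surely, so the lower order terms of the chain rule vanish. Moreover $\partial\Gamma/\partial\Gamma_1=\Gamma^2$ and $\Gamma^2\,\Im\Gamma_1/\Im\Gamma=t_1e^{i\phi}$, where $\phi=2\arg\Gamma\in(0,2\pi)$. Therefore
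\be\label{eig}
\lambda\,g(\Gamma_1)=K\,\E\big[t_1^k\,e^{i(a-b)\phi}g(\Gamma)\,\big|\,\Gamma_1\big].
\ee
Taking moduli and using the symmetry between branches,
\be
|\lambda|\,\E|g(\Gamma)|\le\E\Big[|g(\Gamma)|\sum_{j=1}^Kt_j^k\Big].
\ee
For $k\ge2$ we have $\sum_j t_j^k<1$. Hence $k=1$, $|\lambda|=1$, and the triangle inequality in (\ref{eig}) is an equality.

Thus, almost surely, $g(\Gamma)\neq0$ implies that $g(\Gamma_1)\ne0$ and that $e^{\pm i\phi}g(\Gamma)$ has the argument of $\lambda g(\Gamma_1)$. By symmetry the same holds for every $\Gamma_j$. The positive number $p=\Prob(g(\Gamma)\ne0)$ then obeys $p\le p^K$, so $p=1$. The independent variables $\arg g(\Gamma_1)$ and $\arg g(\Gamma_2)$ coincide, so they are constant. Since $\Gamma$ has the same law, $\arg g(\Gamma)$ equals the same constant. We conclude that $\lambda=e^{\pm i\phi}\ne1$. \qed

A similar use of independent phases, for a different operator, appears in Ref.~\cite{DM}. Lemma~\ref{lem:stab} makes a damped version of the ACAT iteration a contraction near $\mu$, and Theorem~\ref{th:an} follows from this.

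{\it The box distribution.}--Let $\varepsilon_x=Wu_x$ with bounded $u_x$. The model of Ref.~\cite{ACIK} has $u_x$ uniform on $[-1/2,1/2]$. Let ${\cal D}$ be the set of delocalized pairs $(E,W)$. It is open by Theorem~\ref{th:an}(a).

\begin{theorem}\label{th:box}
Let $K\ge2$ and let $u_x$ have any bounded distribution. For every $p<\infty$ and every derivative $\partial^a$ in $(E,W,\eta)$, the moments $\E|\partial^a\Gamma|^p$ are bounded uniformly in $0<\eta\le1$ and on compact subsets of ${\cal D}$. Almost surely, $\Gamma$ and $G$ extend to $C^\infty$ functions on ${\cal D}\times[0,1]$ with positive imaginary parts. At $\eta=0$, the quantities $\rho_{\rm typ}$, $L$ and $\E\rho^q$, for all real $q$, are $C^\infty$ on ${\cal D}$.
\end{theorem}

In particular the spectrum in ${\cal D}$ is purely absolutely continuous, with a smooth positive density in almost every sample. No derivative of these quantities has a jump in ${\cal D}$, whatever the value of the Lyapunov exponent.

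Theorem~\ref{th:an} adds a further statement for the box. Take a compact interval of $W$ in ${\cal D}$. For all small $\sigma$ the rounded boxes (iii) are delocalized on this interval. Their averages are analytic in $W$ and converge uniformly to those of the box as $\sigma\to0$. So a singularity of infinite order for the sharp box, if there were one, would be removed by an arbitrarily small rounding of its edges.

{\it Fractal current and random regular graphs.}--One form of non-ergodicity does hold on the BL. Inject a particle of energy $E$ at the root of a forward tree. The fraction $\theta_x$ of the outgoing current that enters a site $x$ is the product of the branching ratios along the path to $x$, so $\sum_{|x|=n}\theta_x=1$. Fractal statistics of such weights were studied numerically by Monthus and Garel \cite{MG}. With the notation of Eq.~(\ref{ACAT}) at $\eta=0$, put $\tau=|G|^2\,\Im\Gamma_0\sum_{j=1}^K\Im\Gamma_j$ and
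\be\label{Dcur}
D_{\rm cur}=-\frac{\E\big[\tau\sum_{j=1}^Kt_j\ln t_j\big]}{\E[\tau]\,\ln K}.
\ee

\begin{corollary}\label{cor:D}
Let $\nu$ be delocalized, with all moments finite, and not a point mass. For each $c\in(0,1)$, the smallest set of sites in generation $n$ that carries a fraction $c$ of the current almost surely has $K^{nD_{\rm cur}+o(n)}$ elements, and $0<D_{\rm cur}<1$. The dimension $D_{\rm cur}$ is real-analytic along the families (i), (iii) and (iv), and is $C^\infty$ on ${\cal D}$ for bounded disorder.
\end{corollary}

This dimension is a different quantity from the population dynamics exponent of Ref.~\cite{ACIK}. It never reaches the ergodic value at nonzero disorder. The proof that it exists follows the method of Lyons, Pemantle and Peres \cite{LPP} for harmonic measure on random trees.

On an RRG with $N$ sites, let $\rho_x$ be the LDoS at $E+i\eta$. It is the intensity of the eigenfunctions at $x$, summed over a Lorentzian energy window of width $\eta$. Put $I_q(N,\eta)=\sum_x\rho_x^q/(\sum_x\rho_x)^q$.

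\begin{corollary}\label{cor:RRG}
Let $\nu$ be delocalized, with all moments finite. For every $q>0$,
\be\label{RRG}
\lim_{\eta\to0}\lim_{N\to\infty}N^{q-1}I_q(N,\eta)=\frac{\E\rho^q}{(\E\rho)^q},
\ee
where the inner limit is in probability. The right hand side is finite. Throughout the delocalized phase it is real-analytic in $(E,W)$ for Gaussian disorder and $C^\infty$ for the box.
\end{corollary}

{\it Conclusion.}--A non-real solution of the ACAT equation cannot bifurcate or jump. Along an analytic family of distributions, its admissible averages can be singular only where delocalization ends. The proof needs only current conservation and the independence of different branches. The current on the infinite tree is fractal in the whole phase, and this fractality comes with no second transition.

Two limitations should be stated. For the sharp box we prove smoothness in $W$, not analyticity. On RRG the limit $N\to\infty$ in Eq.~(\ref{RRG}) comes before $\eta\to0$, so we do not determine the dimensions $D_q$ of individual eigenfunctions. What follows for the jump reported in Ref.~\cite{ACIK} is that it has no counterpart in the local Green function of the infinite system or in the limit (\ref{RRG}).

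\begin{widetext}
\section{Supplementary material}

Throughout, $0\le\eta\le1$, and $C,c$ denote positive constants that may change from line to line.

\subsection{Elementary bounds and moments of a non-real solution.}

For $a,b\in\Hh$ the Cauchy--Schwarz inequality gives
\be\label{CS}
\frac{|a+b|^2}{\Im a+\Im b}\le\frac{|a|^2}{\Im a}+\frac{|b|^2}{\Im b}.
\ee
From this and the definition of $Z$ we get, for real $v$,
\be\label{Z1}
Z(a)\ge\max\Big\{2,|a|,\frac1{\Im a}\Big\},\qquad Z(-1/a)=Z(a),\qquad Z(a-v+i\eta)\le3(1+v^2)Z(a),
\ee
\be\label{Z2}
Z(a+b)\le Z(a)+\frac{|b|^2}{\Im b}\le Z(a)+Z(b)\le Z(a)Z(b).
\ee
Both maps in Eq.~(\ref{ACAT}) extend to holomorphic maps into $\Omega$,
\be\label{F}
F(v;\pt_1,\dots,\pt_n)=\Big(\frac1{v-i\eta-\sum_j\alpha_j},\ \frac1{v+i\eta-\sum_j\alpha_j^*}\Big),\qquad
w(F)\le3^s(1+v^2)^s\prod_jw(\pt_j).
\ee
The extension of $\Im\gamma$ is $Y=(\alpha-\alpha^*)/2i$. It satisfies $\Re Y\ge|\Im\alpha\,\Im\alpha^*|^{1/2}$ and $w^{-1/s}\le|Y|\le w^{1/s}$. With principal branches, the functions $Y^q$ for $|q|\le s$, $\ln Y$ and $\ln\alpha+\ln\alpha^*$ therefore belong to $B$. By (\ref{F}), the functions $\rho^q$, $\ln\rho$ and $\ln|\Gamma|$ are admissible.

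\begin{lemma}\label{lem:mom}
If $\nu\in{\cal P}_s$ and $\mu$ is a solution on $\Hh$ at $\eta=0$, then $\E Z(\Gamma)^s<\infty$.
\end{lemma}

{\it Proof.} Run two generations of the recursion from independent variables $\Gamma_{jl}$ of law $\mu$, and write $\Sigma=\sum_j\Gamma_j$. We have $|\Gamma_j|^2/\Im\Gamma_j=1/\sum_l\Im\Gamma_{jl}$. So (\ref{CS}) gives
\[
Z(\Gamma)=\frac{1+|\Sigma-v|^2}{\Im\Sigma}\le2(1+v^2)\min_jZ(\Gamma_j)+2\sum_j\min_lZ(\Gamma_{jl}).
\]
Let $M_A=\E\min\{Z(\Gamma),A\}^s$. Truncate the inequality at $A$ and use independence. For every $y>0$,
\[
M_A\le C\,\E\min\{Z(\Gamma_1),Z(\Gamma_2),A\}^s\le Cy^s+C\,\Prob(Z(\Gamma)>y)\,M_A ,
\]
with $C$ independent of $A$ and $y$. Choose $y$ so that $C\,\Prob(Z(\Gamma)>y)\le1/2$, and let $A\to\infty$. \qed

Related bootstrap estimates for the tail of $\Im\Gamma$ appear in Ref.~\cite{LL}.

\subsection{The space of laws and the linearized recursion.}

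A complex measure $m$ on $\Hh$ with $\int Z^sd|m|<\infty$ defines a functional $m(f)=\int f(\gamma,\bar\gamma)\,dm$ on $B$. Let $X$ be the closure of these functionals in the dual of $B$, with norm $\|\cdot\|$. The functions $\kappa=(\alpha-i)/(\alpha+i)$ and $\kappa^*=(\alpha^*+i)/(\alpha^*-i)$ are bounded by $1$ on $\Omega$, so all polynomials in them lie in $B$. By the Stone--Weierstrass theorem on the closed disc, a measure is determined by its functional.

\begin{lemma}\label{lem:X}
(a) If $f$ is holomorphic on $\Omega^n$ and $|f|\le\prod_jw(\pt_j)$, then $|\int f\,dm_1\cdots dm_n|\le\prod_j\|m_j\|$.

(b) If probability measures $m_n$ converge in $X$, then the limit is a probability measure on $\Hh$, the convergence is also weak, and $Z^s$ is uniformly integrable under the $m_n$.
\end{lemma}

{\it Proof.} (a) Integration over $m_n$ leaves a holomorphic function of the other variables that is bounded by $\|m_n\|\prod_{j<n}w(\pt_j)$. Now use induction.

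(b) The function $\psi=Y^{-s}(1+\alpha^s(\alpha^*)^s)$ satisfies $|\psi|\le2w$. At $(\gamma,\bar\gamma)$ it is positive and comparable to $Z^s$. The functions $\psi_k=\psi\,(\kappa\kappa^*)^k$ have norm at most $2$, and $m_n(\psi_k)\to0$ as $k\to\infty$ for each fixed $n$. Since $m_n$ is a Cauchy sequence, this convergence is uniform in $n$. At $(\gamma,\bar\gamma)$ we have $\kappa\kappa^*=1-4/(Z+2)$, so $\psi_k\ge\psi/2$ when $Z$ is large enough, depending on $k$. Hence $Z^s$ is uniformly integrable. The sublevel sets of $Z$ are compact in $\Hh$, so the sequence is tight. Every weak limit point represents the limiting functional, and is therefore unique. \qed

Let $T_{\nu,\eta}(m_1,\dots,m_K)$ be the image of $\nu\otimes m_1\otimes\dots\otimes m_K$ under the first map in Eq.~(\ref{ACAT}). By (\ref{F}) and Lemma~\ref{lem:X}(a), it extends to a symmetric $K$-linear map $X^K\to X$ that is linear in the complex measure $\nu$ and obeys
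\be\label{Tbound}
\|T_{\nu,\eta}(m_1,\dots,m_K)\|\le3^s\|\nu\|_s\prod_j\|m_j\|.
\ee

Fix a delocalized $\nu_0\in{\cal P}_s$ and any solution $\mu_0$ on $\Hh$ for $(\nu_0,0)$. By Lemma~\ref{lem:mom}, $\mu_0\in X$. For $\nu\in{\cal P}_s$ define $P_{\nu,\eta}$ by Eq.~(\ref{P}) with $\xi=\Gamma_2+\dots+\Gamma_K+i\eta-v$, where $v$ has law $\nu$ and the $\Gamma_j$ have law $\mu_0$. Then $T_{\nu,\eta}(m,\mu_0,\dots,\mu_0)=P^*_{\nu,\eta}m$. Write $P=P_{\nu_0,0}$.

\begin{lemma}\label{lem:P}
The operator $P$ is bounded on $B$ and $P^2$ is compact. If $\nu\to\nu_0$ in ${\cal P}_s$ and $\eta\to0$, then $\|P_{\nu,\eta}-P\|\to0$.
\end{lemma}

{\it Proof.} Put $C_\xi f=f\circ\Phi_\xi$. The function $f\big(-1/(\alpha+\xi),-1/(\alpha^*+\xi^*)\big)$ is holomorphic in $(\xi,\xi^*)\in\Omega$. By (\ref{Z1}) and (\ref{Z2}) it is bounded by $\|f\|\,w(\pt)\,w(\xi,\xi^*)$. Hence $\|C_\xi\|\le Z(\xi)^s$, and Cauchy's estimate in $(\xi,\xi^*)$ shows that $\xi\mapsto C_\xi$ is continuous in operator norm. Also
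\be\label{dom}
Z(\xi)^s\le3^s(1+v^2)^s\prod_{j\ge2}Z(\Gamma_j)^s,
\ee
which is integrable. So $P_{\nu,\eta}=\E\,C_\xi$ is a norm-convergent integral.

For compactness let $b=-1/(\alpha+\xi)$. Then $|b|^2/\Im b=1/\Im(\alpha+\xi)\le Z(\xi)$, and (\ref{Z2}) gives $Z(-1/(b+\xi'))\le Z(\xi')+Z(\xi)$ for every $\alpha\in\Hh$. The same holds for the second coordinate. Thus $\Phi_{\xi'}\circ\Phi_\xi$ maps all of $\Omega$ into a compact subset of $\Omega$. By Montel's theorem $C_\xi C_{\xi'}$ is compact, and so is its average $P^2$.

Finally let $\nu_n\to\nu_0$ in ${\cal P}_s$ and $\eta_n\to0$. Couple the potentials so that $v_n\to v$ almost surely. Then $(1+v_n^2)^s$ converges in mean. The bound (\ref{dom}) and dominated convergence give $\E\|C_{\xi_n}-C_\xi\|\to0$. \qed

\subsection{Proof of Theorem \ref{th:an}.}

Since $P1=1$, the operator $KP$ acts on the quotient of $B$ by the constants. Its square is compact there, so its nonzero spectrum consists of eigenvalues. By Lemma~\ref{lem:stab} the spectrum is a compact subset of the closed unit disc that does not contain $1$. Therefore $Q=(1+KP)/2$ has spectral radius less than $1$ on the quotient.

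The space $X_0=\{m\in X:m(1)=0\}$ is an invariant subspace of the dual of this quotient. We may thus give $X_0$ an equivalent norm in which $Q^*$ has norm less than $1$.

Let $\nu=\nu_1+\delta$, where $\nu_1\in{\cal P}_s$ and $\delta$ is a complex measure of mass zero. The damped iteration
\[
\Psi(m)=\tfrac12\,m+\tfrac12\,T_{\nu,\eta}(m,\dots,m)
\]
preserves the affine space $\mu_0+X_0$. Put $\epsilon=\|P_{\nu_1,\eta}-P\|+\|\delta\|_s$. By multilinearity and (\ref{Tbound}), for $\|\nu\|_s$ bounded and $\|m-\mu_0\|\le1$,
\[
\|\Psi(\mu_0)-\mu_0\|\le C\epsilon,\qquad \|D\Psi(m)-Q^*\|\le C\big(\epsilon+\|m-\mu_0\|\big).
\]
Hence there is a small closed ball about $\mu_0$ which $\Psi$ maps into itself, with a fixed contraction ratio less than $1$, whenever $\epsilon$ is small enough. The iterates $\Psi^n(\mu_0)$ converge uniformly in the parameters to a fixed point $m_{\nu,\eta}$, and
\be\label{close}
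\|m_{\nu,\eta}-\mu_0\|\le C\epsilon .
\ee
If $\nu$ is a probability law, all the iterates are probability measures. By Lemma~\ref{lem:X}(b), $m_{\nu,\eta}$ is then a probability measure on $\Hh$, and it solves the ACAT equation.

(a) Take $\delta=0$. By Lemma~\ref{lem:P}, $\epsilon\to0$ as $\nu\to\nu_0$ and $\eta\to0$. For $\eta>0$ the solution is unique, so $m_{\nu_0,\eta}=\mu_{\nu_0,\eta}$. By (\ref{close}), $\mu_0=\lim_{\eta\to0}\mu_{\nu_0,\eta}$. Since $\mu_0$ was an arbitrary solution, the solution at $\eta=0$ is unique.

For $\nu$ near $\nu_0$, the measure $m_{\nu,0}$ is a solution on $\Hh$. So $\nu$ is delocalized, and $m_{\nu,0}=\mu_{\nu,0}$ by the uniqueness just proved, applied to $\nu$. The convergence statement follows from (\ref{close}) and Lemma~\ref{lem:X}(b).

(b) Take $\nu_1=\nu_0$ and $\eta=0$. Each iterate $\Psi^n(\mu_0)$ is a continuous polynomial in $\delta$. The uniform limit $m_{\nu,0}$ is therefore a bounded holomorphic function on a ball $\|\delta\|_s<r$, with values in $X$. When $\nu$ is a probability law it equals $\mu_{\nu,0}$. By Lemma~\ref{lem:X}(a), the average of an admissible $f$ is a bounded multilinear function of $\nu$ and $n$ copies of $m_{\nu,0}$. Hence it is holomorphic on the same ball. \qed

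\subsection{Proof of Theorem \ref{th:box}.}

Fix a compact subset of ${\cal D}$ and let $\eta>0$. All constants below are uniform on this set and in $\eta$. Each moment $\E Z(\Gamma)^s$ is uniformly bounded. For small $\eta$ this follows from Theorem~\ref{th:an}(a) and compactness, and otherwise from the deterministic bound $Z(\Gamma)\le C\eta^{-3}$.

Let $\omega$ be the disorder on a forward tree and $\omega_j$ its restrictions to the $K$ subtrees. For a random variable $\zeta(\omega)$ write $\zeta_j=\zeta(\omega_j)$. Put
\[
S=\eta+\sum_{j=1}^K\Im\Gamma_j,\qquad t_j=\frac{\Im\Gamma_j}{S},\qquad U\zeta=e^{i\phi}\sum_{j=1}^Kt_j\zeta_j,\qquad\phi=2\arg\Gamma .
\]
Note that $\Im\Gamma=|\Gamma|^2S\le1/S$. The derivatives of $\Gamma$ will solve equations of the form $\zeta=U\zeta+R$. We invert $1-U$ in a norm weighted by the mean transmission through an edge,
\[
h(\gamma)=\E\,\frac{\Im\gamma\;\Im\Gamma_0}{|1-\gamma\Gamma_0|^2},
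\]
where $\Gamma_0$ is an independent copy of $\Gamma$.

{\it The weight.} For $\gamma,\gamma'\in\Hh$, the quantity $|1-\gamma\gamma'|$ is at least $|\gamma|\,\Im\gamma'$ and at least $\Im\gamma'/|\gamma'|$. Hence
\[
\frac{(1+|\gamma|^2)(\Im\gamma')^2}{1+|\gamma'|^2}\le|1-\gamma\gamma'|^2\le(1+|\gamma|^2)(1+|\gamma'|^2).
\]
It follows that
\be\label{hZ}
c/Z(\gamma)\le h(\gamma)\le C/Z(\gamma).
\ee

Next, $G=\Gamma/(1-\Gamma\Gamma_0)$ gives $h(\Gamma)\,t_1=\E[\,|G|^2\,\Im\Gamma_0\,\Im\Gamma_1\,|\,\omega\,]$. Given $\omega_1$, the $K$ variables $\Gamma_0,\Gamma_2,\dots,\Gamma_K$ are exchangeable. Let $\tilde\Gamma$ be the output of the recursion applied to them and to $v$. It has the law of $\Gamma$, and $G=\tilde\Gamma/(1-\tilde\Gamma\Gamma_1)$. Therefore
\be\label{inv}
K\,\E[h(\Gamma)\,t_1\,|\,\omega_1]=\Im\Gamma_1\,\E\Big[|G|^2\sum_{j\ne1}\Im\Gamma_j\,\Big|\,\omega_1\Big]
\le\E\Big[\frac{\Im\Gamma_1\,\Im\tilde\Gamma}{|1-\Gamma_1\tilde\Gamma|^2}\,\Big|\,\omega_1\Big]=h(\Gamma_1).
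\ee
At $\eta=0$ the same computation gives equality.

\begin{lemma}\label{lem:res}
Let $p\ge2$ and $\|\zeta\|^p=\E[h(\Gamma)|\zeta|^p]$. If $\|\zeta\|<\infty$ and $\zeta=U\zeta+R$, then $\|\zeta\|\le C_p\|R\|$.
\end{lemma}

{\it Proof.} The gain comes from strict convexity, as in the weak disorder arguments of Refs.~\cite{ASW,FHS}. In the sum $\sum_j t_j\zeta_j$, move a weight $\min(t_1,t_2)$ from each of $\zeta_1$ and $\zeta_2$ to their midpoint. The inequalities of Jensen and Clarkson give
\[
|U\zeta|^p\le\sum_jt_j|\zeta_j|^p-2^{1-p}\min(t_1,t_2)\,|\zeta_1-\zeta_2|^p .
\]
Together with (\ref{inv}) this shows that $U$ has norm at most $1$. It also shows that
\be\label{defect}
2^{1-p}\,\E\big[h(\Gamma)\min(t_1,t_2)|\zeta_1-\zeta_2|^p\big]\le\|\zeta\|^p-\|U\zeta\|^p\le p\,\|\zeta\|^{p-1}\|R\|.
\ee

Choose a constant $M\ge2$ with $\Prob(Z(\Gamma)\le M)\ge1/2$. Let $\chi$ be the indicator of $\Im\Gamma\le M$. Put $\zeta_*=\E[\zeta\,|\,Z(\Gamma)\le M]$, $y=\zeta-\zeta_*$ and $d=\|\chi y\|$.

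Suppose that $\chi_1=1$ and $Z(\Gamma_j)\le M$ for $j\ge2$. Then $c\le S\le C$, $\min(t_1,t_2)\ge c\,\Im\Gamma_1$ and $Z(\Gamma)\le C(1+|\Gamma_1|^2)$. By (\ref{hZ}), $h(\Gamma)\min(t_1,t_2)\ge c\,h(\Gamma_1)$ on this event. Restrict the left side of (\ref{defect}) to the event and apply Jensen's inequality in $\omega_2$. This gives
\be\label{dbound}
d^{\,p}\le C\|\zeta\|^{p-1}\|R\|.
\ee

To control $\zeta_*$ and the rest of $y$ we use the equation
\be\label{yeq}
y-Uy=R-\zeta_*(1-U1).
\ee
Let ${\cal E}$ be the event that $Z(\Gamma_j)\le M$ for all $1\le j\le K$. It has probability at least $2^{-K}$. On ${\cal E}$ we have $\chi=\chi_j=1$ and $Z(\Gamma)\le C$. So on ${\cal E}$ we have $h(\Gamma)\ge c$ and
\[
|1-U1|\ge\sin(\phi/2)=\Im\Gamma/|\Gamma|\ge2/Z(\Gamma)\ge c .
\]
Taking the norm of (\ref{yeq}) on ${\cal E}$, where $y-Uy=\chi y-U(\chi y)$, gives $c|\zeta_*|\le2d+\|R\|$.

Where $\chi=0$ we have $S<1/M$, so all $\chi_j=1$ and again $Uy=U(\chi y)$. Then (\ref{yeq}) gives $\|(1-\chi)y\|\le d+\|R\|+C|\zeta_*|$. Adding these bounds and using (\ref{dbound}),
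\[
\|\zeta\|\le C(d+\|R\|)\le C\|\zeta\|^{1-1/p}\|R\|^{1/p}+C\|R\| .
\]
Young's inequality completes the proof. \qed

{\it Derivatives.} For $\eta>0$, $\Gamma$ is smooth in $(E,W,\eta)$. Its derivatives and $1/\Im\Gamma$ have deterministic bounds, which depend on $\eta$. We bound all moments of $\partial^a\Gamma$ uniformly by induction on $|a|$, starting from $|\Gamma|\le Z(\Gamma)$. Differentiating Eq.~(\ref{ACAT}) gives
\[
\partial^a\Gamma=\Gamma^2\sum_{j=1}^K\partial^a\Gamma_j+R_a .
\]
Here $R_a$ is a polynomial in $\Gamma$, the root variable $u$, and derivatives of the $\Gamma_j$ of order less than $|a|$.

Thus $\zeta=\partial^a\Gamma/\Im\Gamma$ is bounded and solves $\zeta=U\zeta+R_a/\Im\Gamma$. All moments of $R_a/\Im\Gamma$ are uniformly bounded, by the induction hypothesis and $1/\Im\Gamma\le Z(\Gamma)$. Lemma~\ref{lem:res} then bounds $\|\zeta\|$ for every $p\ge2$. By (\ref{hZ}) and the Cauchy--Schwarz inequality,
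\[
\big(\E|\partial^a\Gamma|^{p/2}\big)^2\le\E\big[h(\Gamma)|\zeta|^p\big]\;\E\big[(\Im\Gamma)^p/h(\Gamma)\big]\le C .
\]
This closes the induction.

By the chain rule and (\ref{F}), the same bounds hold for all derivatives of $G$, $1/\Im\Gamma$, $\rho^q$, $\ln\rho$ and $\ln|\Gamma|$. Let $O$ be an open rectangle with closure in ${\cal D}$. By Fubini's theorem, all derivatives of these functions are almost surely square integrable on $O\times(0,1)$. By Sobolev embedding the functions extend smoothly to the closure. The imaginary parts stay positive because their reciprocals extend too. Countably many rectangles cover ${\cal D}$.

The averages have bounded derivatives of all orders on $O\times(0,1)$, so they also extend smoothly. By Theorem~\ref{th:an}(a), their values at $\eta=0$ are the averages with respect to $\mu_{\nu,0}$. \qed

\subsection{Proofs of the corollaries and the meaning of delocalization.}

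{\it Proof of Corollary~\ref{cor:D}.} At $\eta=0$ we use the random field $(v_x,\Gamma_x)$ on the forward tree that obeys Eq.~(\ref{ACAT}), with the $\Gamma_x$ of each generation independent, of law $\mu_{\nu,0}$, and independent of the earlier potentials. It exists by Kolmogorov's extension theorem. By Theorem~\ref{th:an}(a) it is the limit in law of the field of Green functions as $\eta\to0$. Now let $\omega$ denote this field.

Consider the Markov chain that moves from $\omega$ to $\omega_j$ with probability $t_j$. It visits the site $x$ with probability $\theta_x$. By the equality in (\ref{inv}), the measure $h(\Gamma)\,d\Prob$ is invariant, and it is equivalent to $\Prob$. If $A$ is an invariant set, then $1_A(\omega)=\sum_jt_j1_A(\omega_j)$. Since all $t_j>0$, this gives $\Prob(A)=\Prob(A)^K$. So the chain is ergodic.

By Birkhoff's theorem, along almost every trajectory $x_n$,
\[
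-\frac1n\ln\theta_{x_n}\ \longrightarrow\ -\frac{\E\big[h(\Gamma)\sum_jt_j\ln t_j\big]}{\E\,h(\Gamma)}=D_{\rm cur}\ln K .
\]
The last equality uses $h(\Gamma)=\E[\tau\,|\,\omega]$. Hence all but a vanishing fraction of the current enters sites with $\theta_x=K^{-nD_{\rm cur}+o(n)}$. This gives the stated number of sites.

We have $D_{\rm cur}>0$ because $0<t_j<1$. If $D_{\rm cur}=1$, then $t_j=1/K$ almost surely. By independence $\Im\Gamma$ is then constant, so $|\Gamma|^2=1/K$ and $\Re\Gamma$ takes at most two values. The same is then true of $v-\sum_j\Re\Gamma_j=K\,\Re\Gamma$. If $\Re\Gamma$ took two values, the left side would take at least $K+1\ge3$. So $\Re\Gamma$ is constant, and hence $v$ is constant, which was excluded.

The integrands in Eq.~(\ref{Dcur}) are admissible for large $s$. To see this, replace $|G|^2$ by the product of the two components of $F$, and each $\Im\Gamma_j$ by $Y_j$. All $Y_j$ and their sum lie in the right half-plane, so the logarithms are holomorphic. Analyticity follows from Theorem~\ref{th:an}(b). For bounded disorder, smoothness follows from the derivative bounds of Theorem~\ref{th:box} and the chain rule. \qed

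{\it Proof of Corollary~\ref{cor:RRG}.} At fixed $\eta>0$, $\rho_x$ is bounded. By the Combes--Thomas estimate it is uniformly approximated by a function of the ball of radius $R$ about $x$, with an error that vanishes as $R\to\infty$. With probability tending to one, all but $o(N)$ of these balls are trees. The potentials in disjoint balls are independent. Chebyshev's inequality therefore shows that $N^{-1}\sum_x\rho_x^q$ converges in probability to the BL value of $\E\rho^q$ at the same $\eta$. The limit $\eta\to0$ follows from Theorem~\ref{th:an}(a) and (\ref{F}) with $s\ge\max(q,1)$. The regularity of the limit is given by Theorems~\ref{th:an} and \ref{th:box}. \qed

{\it The definition of the delocalized phase.} Both facts quoted in the main text rest on the zero--one law of Ref.~\cite{AW}. If a law on the closed half-plane solves Eq.~(\ref{ACAT}) at $\eta=0$, then $p=\Prob(\Im\Gamma=0)$ obeys $p=p^K$, so $p\in\{0,1\}$.

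Suppose that $\nu$ has no atoms. Then $\Prob(|\Gamma|>1/\delta)\le\sup_x\nu([x-\delta,x+\delta])$, which tends to zero with $\delta$. So the laws $\mu_{\nu,\eta}$ are tight in the closed half-plane. Every limit point as $\eta\to0$ solves the equation at $\eta=0$, since the denominator vanishes with probability zero. If $\nu$ is not delocalized, every limit point has $p=1$. Hence $\Im\Gamma\to0$ in probability.

For general disorder and almost every $E$, the boundary value $\Gamma(E+i0)$ is almost surely finite and nonzero, and it solves the equation. If $p=0$, then $\nu$ is delocalized. Conversely, if $\nu\in{\cal P}_s$ is delocalized, then $p=0$ by Theorem~\ref{th:an}(a). The energies with $p=0$ are those where $\Im G(E+i0)>0$, and they form the essential support of the absolutely continuous spectrum.

\end{widetext}

\end{document}
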